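\documentclass{amsproc}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\nm}[1]{\Vert#1\Vert}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\AAA}{{\mathcal A}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\dist}{{\rm dist}}

\begin{document}

\title[Simplices of minimal diffeomorphisms]
{Every Choquet simplex is the simplex of invariant measures
of a minimal diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 37C40, secondary 37B05, 46A55.}
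\keywords{minimal diffeomorphism, Choquet simplex, automorphic measure,
Liouville number, fast approximation by conjugation}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension at least two with a free
circle action $R$. For any Liouville number $\alpha$ and any metrizable Choquet
simplex $K$, we construct minimal volume preserving $C^\infty$ diffeomorphisms,
arbitrarily close to $R_\alpha$, whose invariant probability measures form a
copy of $K$. On tori and odd dimensional spheres of dimension at least two,
every simplex is also obtained from a real analytic diffeomorphism. If the
volume need not be preserved, the simplices of automorphic measures of all
exponents can be prescribed simultaneously.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a homeomorphism of a compact metric space $X$. Denote by $\PP(X)$
the space of Borel probability measures on $X$ with the weak$^*$ topology, and
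by $\MM(f)$ the subset of $f$-invariant ones. We call $f$ {\em minimal} if all
its orbits are dense, or equivalently, if every element of $\MM(f)$ has full
support.

By a {\em simplex} we mean a metrizable Choquet simplex. This is a nonempty
compact convex metrizable subset of a locally convex space, each point of which
is the barycenter of a unique probability measure on the extreme points. By the
ergodic decomposition theorem, $\MM(f)$ is a simplex whose extreme points are
the ergodic measures. Simplices are far from being determined by the number of
their extreme points:
\begin{itemize}
\item the extreme points may form a closed set, as in $\PP(X)$;
\item they may be dense, as in the Poulsen simplex;
\item they may form a copy of any nonempty Polish space (\cite{Ha}).
\end{itemize}

T. Downarowicz \cite{D} proved that every simplex is affinely homeomorphic to
$\MM(f)$ for some minimal subshift $f$. The smooth version of the problem asks
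which simplices occur for minimal diffeomorphisms of closed manifolds. It is
easy to obtain any simplex on a minimal {\em subset}, by embedding a subshift
in a horseshoe. (See \cite{LT} for recent work on the smooth realization of
entropy functions.) The difficulty is to make the whole manifold minimal and to
exclude all other measures.

A minimal homeomorphism of the circle is uniquely ergodic. H. Furstenberg
\cite{Fu} found a minimal analytic diffeomorphism of $\T^2$ which is not. On
manifolds with a free circle action, A. Fathi and M. Herman \cite{FH}
constructed minimal uniquely ergodic diffeomorphisms, and A. Windsor \cite{W}
constructed minimal ones with a prescribed number of ergodic measures. In the
analytic category, B. Fayad and A. Katok \cite{FK2} obtained unique ergodicity
on odd dimensional spheres, and S. Banerjee and P. Kunde \cite{BK} obtained any
finite number of ergodic measures on the torus. M. Foreman and B. Weiss
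\cite{FW} transferred Downarowicz's theorem to circular systems, the symbolic
models of Anosov--Katok diffeomorphisms. Such a model describes a
diffeomorphism only almost everywhere, so it does not determine $\MM(f)$. The
Denjoy--Rees technique \cite{BCL} gives much freedom on manifolds, but yields
only homeomorphisms. To our knowledge the smooth problem has remained open. We
show that every simplex occurs.

Throughout, $M$ is a closed connected $C^\infty$ manifold of dimension
$d\geq2$, $\{R_t\}$ is a free $C^\infty$ action of $\T=\R/\Z$ on $M$, and $m$
is an invariant probability measure with a positive smooth density. Let $G$ be
the group of $C^\infty$ diffeomorphisms preserving $m$, and let $F_\alpha$ be
the $C^\infty$ closure of $\{HR_\alpha H^{-1}:H\in G\}$. For a simplex $K$ and
a point $\kappa\in K$, we say that $f\in G$ is {\em of type $(K,\kappa)$} if
$f$ is minimal and there is an affine homeomorphism from $K$ onto $\MM(f)$
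sending $\kappa$ to $m$.

\begin{Theorem}\label{T1}
For any Liouville number $\alpha$, any simplex $K$ and any $\kappa\in K$, the
diffeomorphisms of type $(K,\kappa)$ are $C^\infty$ dense in $F_\alpha$.
\end{Theorem}

\begin{Theorem}\label{T2}
Let $M$ be $\T^d$ $(d\geq2)$ or $S^{2k-1}$ $(k\geq2)$, with the standard
volume. For any simplex $K$ and any $\kappa\in K$, there is a real analytic
diffeomorphism of $M$ of type $(K,\kappa)$.
\end{Theorem}

For instance, $\T^2$ and $S^3$ carry minimal analytic diffeomorphisms for which
the volume is ergodic and $\MM(f)$ is the Poulsen simplex. Any probability
measure on any Polish space occurs as the ergodic decomposition of the volume.
Also, every simplex is the trace simplex of a simple crossed product
$C(S^3)\rtimes_f\Z$. Note that in Theorem \ref{T2} we do not prescribe
$\alpha$.

The method also controls quasi-invariant measures. Denote by $Jf>0$ the
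Jacobian of a diffeomorphism $f$ with respect to $m$. For $s\in\R$, a measure
$\mu\in\PP(M)$ is called {\em $s$-automorphic} if
$$
\int (Jf)^s\,\varphi\circ f\,d\mu=\int\varphi\,d\mu,\qquad
\forall\varphi\in C(M).
$$
Thus $0$-automorphic means invariant, and $m$ is $1$-automorphic. Let $\AAA(f)$
be the set of pairs $(s,\mu)$ such that $\mu$ is $s$-automorphic. It is closed
in $\R\times\PP(M)$, and its nonempty slices are simplices. For a $C^2$ circle
diffeomorphism with irrational rotation number, each slice is a single point,
by a theorem of R. Douady and J.-C. Yoccoz \cite{DY}.

Call a closed set $\Sigma\subset\R\times[0,1]^\N$ a {\em simplex bundle} if its
slice $\Sigma_s$ is a simplex for every $s\in\R$. Such bundles are known to
occur as bundles of KMS states of flows on $C^*$-algebras (\cite{BEK,ET}).

\begin{Theorem}\label{T3}
Let $\alpha$ be a Liouville number, $\Sigma$ a simplex bundle and
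$\kappa\in\Sigma_1$. Arbitrarily $C^\infty$ close to $R_\alpha$ there is a
minimal diffeomorphism $f$ with a homeomorphism $\Sigma\to\AAA(f)$ which
preserves $s$, is affine on each slice, and sends $\kappa$ to $(1,m)$.
\end{Theorem}

In particular, the exponents for which uniqueness fails can form any closed
subset of $\R$.

Conjugation by an element of $G$ does not change the type. Hence Theorem
\ref{T1} reduces to the following.

\begin{proposition}\label{p1}
Every $C^\infty$ neighbourhood of $R_\alpha$ contains an element of $F_\alpha$
of type $(K,\kappa)$.
\end{proposition}

We use approximation by conjugation \cite{AK} with the polynomial estimates of
\cite{FS}. The guiding idea comes from S. Matsumoto's realization \cite{Ma} of
the Krieger types by circle diffeomorphisms with a given Liouville rotation
number. There a model $\hat h$, affine off a small set, is fixed before the
rational approximation is chosen, and is then lifted by a cyclic covering.
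Successive lifts act independently, so the limit has the structure of an
infinite product. Our models are translations along most of each orbit of $R$.
Each defines a Markov operator, and the independence of the lifts means that
these operators multiply. The main new step is Proposition \ref{p4}: every
doubly stochastic operator is obtained in this way, uniformly over all orbits.

\section{The fast approximation scheme}

Let $B=M/\T$, a closed connected manifold of dimension $d-1$. We identify
functions and measures on $B$ with $R$-invariant functions and measures on $M$.
In particular $m$ is also a measure on $B$. Define $A:C(M)\to C(B)$ by
$$A\psi=\int_\T\psi\circ R_t\,dt.$$
For functions, $\nm{\cdot}$ is the supremum norm. Let $\Lambda\subset C(M)$ be
the compact set of $1$-Lipschitz functions of norm at most $1$. For a signed
measure $\mu$ on $M$, put $\nm{\mu}=\sup_{\varphi\in\Lambda}\abs{\mu(\varphi)}$.
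This norm induces the weak$^*$ topology on $\PP(M)$, and the norm of a positive
measure is its mass.

For $0<\epsilon<1$, let $\OO_\epsilon\subset\PP(M)$ be the set of measures
which charge every open $\epsilon$-ball. It is open, being defined by
\begin{equation}\label{ball}
\min_{z\in M}\mu(\varphi_z)>0,\qquad
\varphi_z=\max\{0,\epsilon-\dist(z,\cdot)\}\in\Lambda.
\end{equation}

Embed $M$ in a Euclidean space and fix $C^r$ norms $\nm{\cdot}_r$ for maps from
$M$ to that space. A sequence of diffeomorphisms $(g_q)_{q\in\N}$ is called an
{\em admissible family} if $g_q$ commutes with $R_{1/q}$, and if for each $r$
there are $C$ and $N$ with $\nm{g_q^{\pm1}}_r\leq Cq^N$ for all $q$. If $(g_q)$
and $(g_q')$ are admissible, so are $(g_{Lq})$ for $L\in\N$ and, by the
Fa\`a di Bruno formula, $(g_qg_q')$.

For $H\in G$ and any irrational $\beta$, we have
$\MM(HR_\beta H^{-1})=H_*\PP(B)$. A {\em marking} of $H$ is a continuous affine
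map $\Phi:K\to H_*\PP(B)$ such that $\Phi(\kappa)=m$. It need not be injective.
Fix a metric on $K$. The inductive step of the construction is as follows.

\begin{proposition}\label{p2}
Let $\Phi$ be a marking of $H\in G$ and let $0<\epsilon<1$. There is an
admissible family $(g_q)$ in $G$ such that for every $q$, the diffeomorphism
$H'=Hg_q$ has a marking $\Phi'$ with the following properties.

\noindent{\rm (i)} $\nm{\Phi'(x)-\Phi(x)}<\epsilon$ for all $x\in K$.

\noindent{\rm (ii)} Every element of $H'_*\PP(B)$ is at distance less than
$\epsilon$ from $\Phi(K)$.

\noindent{\rm (iii)} If $\Phi'(x)=\Phi'(x')$, then $\dist(x,x')<\epsilon$.

\noindent{\rm (iv)} $H'_*\PP(B)\subset\OO_\epsilon$.
\end{proposition}

It is proved in Sections 3--5. The Liouville condition, which says that
$\inf_{p/q}q^N\abs{\alpha-p/q}=0$ for every $N$, enters only through the next
lemma.

\begin{lemma}\label{l21}
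For any diffeomorphism $H$ and any admissible family $(g_q)$, the map
$HR_\alpha H^{-1}$ lies in the $C^\infty$ closure of
$\{Hg_qR_\alpha(Hg_q)^{-1}:q\in\N\}$.
\end{lemma}

{\sc Proof}. Put $H'=Hg_q$. By the Fa\`a di Bruno formula, the $t$-derivatives
of $H'R_tH'^{-1}$ and $HR_tH^{-1}$ have $C^r$ norm at most $Cq^N$, with $C$ and
$N$ independent of $q$ and $t$. The two maps coincide for $t=p/q$. Hence
$$
\nm{H'R_\alpha H'^{-1}-HR_\alpha H^{-1}}_r\leq2Cq^N\abs{\alpha-p/q},
$$
and the right hand side can be made arbitrarily small. \qed

\bigskip
Let us deduce Proposition \ref{p1}. Fix a complete metric $D$ on the group of
$C^\infty$ diffeomorphisms. Start with $H_0={\rm Id}$, $\Phi_0\equiv m$ and a
small $\epsilon_1>0$, and write $f_n=H_nR_\alpha H_n^{-1}$.

Given $H_{n-1}$, $\Phi_{n-1}$ and $\epsilon_n$, Proposition \ref{p2} and Lemma
\ref{l21} provide $H_n$ and $\Phi_n$ which satisfy (i)--(iv) and
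$D(f_n,f_{n-1})<\epsilon_n$. Let $U_n$ be the set of measures in
$\OO_{\epsilon_n}$ at distance less than $\epsilon_n$ from $\Phi_{n-1}(K)$. It
is an open set containing $\MM(f_n)$. Since $\PP(M)$ and $K$ are compact and
invariance passes to limits, there is $\rho_n>0$ such that
\begin{eqnarray}
D(f,f_n)\leq\rho_n&\Longrightarrow&\MM(f)\subset U_n,\label{e21}\\
\dist(x,x')\geq\epsilon_n&\Longrightarrow&
\nm{\Phi_n(x)-\Phi_n(x')}>2\rho_n.\label{e22}
\end{eqnarray}
Put $\epsilon_{n+1}=\frac12\min\{\epsilon_n,\rho_n\}$, so that
$\sum_{j>n}\epsilon_j\leq\rho_n$.

Then $f_n$ converges to some $f\in F_\alpha$ with
$D(f,R_\alpha)\leq2\epsilon_1$, and $\Phi_n$ converges uniformly to a
continuous affine map $\Phi$ with $\Phi(\kappa)=m$. Since $\Phi_n(x)$ is
$f_n$-invariant, $\Phi(K)\subset\MM(f)$. By (\ref{e22}), $\Phi$ is injective.
By (\ref{e21}), every $\mu\in\MM(f)$ lies in all the $U_n$. So $\mu$ belongs to
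the compact set $\Phi(K)$ and has full support. Thus $f$ is of type
$(K,\kappa)$.

\section{Invariant measures: the construction of $\hat h$}

Let $\DD$ be the semigroup of {\em doubly stochastic} operators, that is,
positive linear operators $P$ on $C(B)$ with $P1=1$ and
$m(P\varphi)=m(\varphi)$. We write $P\varphi(y)=\int\varphi(z)P(y,dz)$, and
give $\DD$ the strong operator topology. Let $G_q\subset G$ be the group
generated by the flows of the smooth divergence free vector fields which are
invariant under $R_{1/q}$.

We call $P\in\DD$ {\em realizable} if for any compact $F\subset C(B)$ and
$\eta>0$, there are an admissible family $g_q\in G_q$ and an integer $L$ such
that
\begin{equation}\label{real}
\nm{A(\xi\circ g_q)-P\varphi}\leq\nm{A\xi-\varphi}+\eta(1+\nm{\xi})
\end{equation}
for all $q\in\N$, all $\varphi\in F$, and all $\xi\in C(M)$ invariant under
$R_{1/(Lq)}$. Rapidly oscillating functions $\xi$ are allowed for the sake of
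the next lemma.

\begin{lemma}\label{l31}
The realizable operators form a closed subsemigroup of $\DD$.
\end{lemma}

{\sc Proof}. Strong convergence in $\DD$ is uniform on compact sets, which gives
closedness. Let $(g_q)$ and $L$ realize $P$ on $P'F$, and let $(g'_q)$ and $L'$
realize $P'$ on $F$, both with error $\eta$. If $\xi$ is invariant under
$R_{1/(LL'q)}$, then $\xi\circ g'_{Lq}$ is invariant under $R_{1/(Lq)}$. Two
applications of (\ref{real}) show that $(g'_{Lq}g_q)$ and $LL'$ realize $PP'$
on $F$ with error $2\eta$. \qed

\bigskip
A {\em chart} is a smooth embedding of $[0,1]^{d-1}$ in $B$ in which $m$ is a
constant multiple of the Lebesgue measure. Any embedded cube becomes a chart
after the triangular change of variables given by the successive conditional
distribution functions of $m$. The complement of the cut locus of a point is an
open cell of full measure, so there are charts of measure arbitrarily close to
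$1$. Over a chart, $M$ has coordinates $(\theta,y)\in\T\times[0,1]^{d-1}$ in
which $R_t(\theta,y)=(\theta+t,y)$ and $m$ is a multiple of $d\theta\,dy$.

We call $S\in\DD$ {\em local} if there is a compact set $E$ in the interior of
a chart such that $S(y,E)=1$ for $y\in E$ and $S(y,\cdot)=\delta_y$ for
$y\notin E$. To realize such operators we need a standard lemma, which goes
back to \cite{AK}.

\begin{lemma}\label{l32}
Let a box in $\R^d$, $d\geq2$, be divided by a grid into congruent boxes, and
take smaller closed concentric boxes, called cores, which are translates of one
another. Any permutation of the cores by translations extends to a finite
composition of flows of divergence free vector fields supported in the interior
of the large box.
\end{lemma}

{\sc Proof}. In a planar rectangle centered at $0$, take a centrally symmetric
disc containing a given compact subset of the interior. Foliate it by centrally
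symmetric closed curves, round near $0$, and let $u$ be the enclosed area. The
Hamiltonian flow of $u$ has period $1$ and commutes with $-{\rm Id}$, so its
time $1/2$ map is $-{\rm Id}$. Replace $u$ by a function of $u$ which vanishes
near the boundary of the disc, and multiply by a cutoff function of the other
$d-2$ coordinates. We get a flow in a box which performs a half turn on any
prescribed compact part of the interior.

To interchange two adjacent cores, give a half turn to the union of their two
boxes, and then to each of the two boxes. These transpositions generate all
permutations. \qed

\begin{lemma}\label{l33}
Every local operator $S$ is realizable.
\end{lemma}

{\sc Proof}. We use several staggered grids, so that no orbit spends much time
near their boundaries. Devices of this kind appear in \cite{FH,W,FK1}.

Take large integers $J$ and $N$. For $1\leq j\leq J$, consider the grid of half
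open cubes of side $1/N$ in $\R^{d-1}$, shifted by $\frac{j}{JN}(1,\dots,1)$.
Its cubes $C_a$ with closure in $(0,1)^{d-1}$ form a box $W_j$, which contains
$E$ if $N$ is large. Since $S$ is local and preserves $m$, the matrix
$$
s_{ab}=\frac1{m(C_a)}\int_{C_a}S(y,C_b)\,dm(y)
$$
is doubly stochastic. By Birkhoff's theorem, it is a convex combination of
permutation matrices $\sigma$ with weights $t_{j\sigma}>0$.

Divide $[0,1]$ into intervals $I_{j\sigma}$ of length $t_{j\sigma}/J$, and let
$n_0$ be their number. Let $I'_{j\sigma}$ be the concentric closed subinterval
of relative length $1-1/J$. Let $C_a'$ be the set of points of $C_a$ at
distance at least $1/(3JN)$ from its boundary. On $I_{j\sigma}\times W_j$,
define $\hat h$ by Lemma \ref{l32} so that it translates
$I'_{j\sigma}\times C_a'$ onto $I'_{j\sigma}\times C'_{\sigma(a)}$ for each
$a$. Elsewhere in $[0,1]^d$, let $\hat h$ be the identity.

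Write $\hat h=(\hat h^1,\hat h^2)$, and define its lift by the cyclic $q$-fold
covering:
$$
h_q\Bigl(\frac{i+\theta}q,\,y\Bigr)=
\Bigl(\frac{i+\hat h^1(\theta,y)}q,\ \hat h^2(\theta,y)\Bigr),
\qquad 0\leq i<q,\ \ 0\leq\theta\leq1.
$$
Extend $h_q$ to $M$ by the identity. Then $h_q\in G_q$ and
$\nm{h_q^{\pm1}}_r\leq C(r)q^r$, so $(h_q)$ is admissible.

We verify (\ref{real}) at a point $y$ of the chart; elsewhere it is trivial.
Call $j$ {\em good} if $y$ is at distance at least $1/(3JN)$ from every
hyperplane of the $j$-th grid. Each coordinate of $y$ excludes at most one $j$.
Hence the intervals $I'_{j\sigma}$ with $j$ good have total length at least
$1-d/J$. On each of them $\hat h(\theta,y)=(\theta,y_{j\sigma})$, where
$y_{j\sigma}\in C_{\sigma(a)}$ if $y\in C_a$, and $y_{j\sigma}=y$ if
$y\notin W_j$.

Let $\xi$ be invariant under $R_{1/(Lq)}$. Then
$A(\xi\circ h_q)(y)=\int_0^1\xi(h_q(\theta/q,y))\,d\theta$, and the function
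$\theta\mapsto\xi(\theta/q,y_{j\sigma})$ has period $1/L$ and mean
$A\xi(y_{j\sigma})$. Therefore
$$
\Bigl|A(\xi\circ h_q)(y)-\sum_{j\ {\rm good}}\sum_\sigma
\abs{I'_{j\sigma}}\,\varphi(y_{j\sigma})\Bigr|
\leq\nm{A\xi-\varphi}+\Bigl(\frac dJ+\frac{2n_0}L\Bigr)\nm{\xi}.
$$
Let $\omega_N$ be the largest oscillation of a function of $F\cup SF$ on a cube
of side $1/N$. If $j$ is good and $y\in C_a$, then
$\sum_\sigma t_{j\sigma}\varphi(y_{j\sigma})$ is within $\omega_N$ of the mean
of $S\varphi$ on $C_a$, hence within $2\omega_N$ of $S\varphi(y)$. If
$y\notin W_j$, it equals $\varphi(y)=S\varphi(y)$. So the double sum above
differs from $S\varphi(y)$ by at most $2\omega_N+d\nm{\varphi}/J$. Choosing
$J$, then $N$, then $L$ large, we obtain (\ref{real}). \qed

\section{Invariant measures: the proof that every operator is realizable}

It is classical that doubly stochastic operators are weak limits of measure
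preserving transformations (\cite{Br}). We need a statement which is valid on
every orbit of $R$ and is compatible with polynomial estimates.

\begin{proposition}\label{p4}
Every $P\in\DD$ is realizable. In particular, for any compact $F'\subset C(M)$
and $\eta>0$, there is an admissible family $g_q\in G_q$ such that
\begin{equation}\label{e41}
\max_{\psi\in F'}\nm{A(\psi\circ g_q)-PA\psi}<\eta,\qquad\forall q\in\N.
\end{equation}
\end{proposition}

\begin{lemma}\label{l41}
Every neighbourhood of the identity in $\DD$ contains a product $S$ of local
operators such that $\nm{S\varphi}\leq C\,m(\abs\varphi)$ for some constant $C$
and all $\varphi\in C(B)$.
\end{lemma}

{\sc Proof}. Cover $B$ by compact sets $E_1,\dots,E_k$, each in the interior of
a chart. Let $\chi_i:B\to[0,1]$ be continuous, supported in the interior of the
$i$-th chart, and equal to $1$ near $E_i$. Let $\rho$ be an even continuous
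probability density on $\R^{d-1}$. In the coordinates of the $i$-th chart, put
$$
S_i\varphi(y)=\varphi(y)+\int\chi_i(y)\chi_i(z)\rho(y-z)
\bigl(\varphi(z)-\varphi(y)\bigr)\,dz.
$$
The kernel is symmetric, so $S_i$ is a local element of $\DD$. It tends to the
identity as the support of $\rho$ shrinks to $0$.

As a Markov transition, $S_i$ either leaves a point where it is or makes a jump
with bounded density. If the support of $\rho$ is small, a point of $E_i$ jumps
with probability one. So the chain which applies $S_1,\dots,S_k$ in turn jumps
at least once, wherever it starts. On the event that the first jump occurs at
step $i$, its distribution after that step is at most a constant times $m$.
The later steps preserve this bound. Thus $S=S_1\cdots S_k$ satisfies
$S(y,\cdot)\leq Cm$ for all $y$. \qed

\begin{lemma}\label{l42}
For any $P\in\DD$ and $\delta>0$, there is a local operator $P'$ such that
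$m(\abs{P'\varphi-P\varphi})\leq4\delta\nm\varphi$ for all $\varphi\in C(B)$.
\end{lemma}

{\sc Proof}. Take a continuous $\chi:B\to[0,1]$, supported in the interior of a
chart, with $m(\chi)>1-\delta$. The measure $\varphi\mapsto m(\chi P\varphi)$
is at most $m$, so it has a density $p$ with $0\leq p\leq1$. The nonnegative
functions $a=\chi(1-P\chi)$ and $b=\chi(1-p)$ have the same integral. Put
$$
P'\varphi=(1-\chi)\varphi+\chi P(\chi\varphi)+a\,\frac{m(b\varphi)}{m(a)},
$$
omitting the last term if $m(a)=0$. Then $P'1=1$ and $m(P'\varphi)=m(\varphi)$,
and $P'$ is local with $E={\rm supp}\,\chi$. Both $P$ and $P'$ dominate the
positive operator $\varphi\mapsto\chi P(\chi\varphi)$. Hence
$\abs{P'\varphi-P\varphi}\leq2\nm\varphi(1-\chi P\chi)$. Finally
$m(1-\chi P\chi)\leq m(1-\chi)+m(P(1-\chi))<2\delta$. \qed

\bigskip
{\sc Proof of Proposition \ref{p4}}. Let $F\subset C(B)$ be compact. Choose $S$
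by Lemma \ref{l41} so that $SP$ is close to $P$ on $F$. Then choose $P'$ by
Lemma \ref{l42} with $\delta$ much smaller than $1/C$. Since
$\nm{SP'\varphi-SP\varphi}\leq4C\delta\nm\varphi$, the product $SP'$ of local
operators is close to $P$ on $F$. By Lemmas \ref{l31} and \ref{l33}, $P$ is
realizable.

For (\ref{e41}), apply (\ref{real}) with $\xi=\varphi=A\psi$. It remains to
compare $A(\psi\circ g_q)$ with $A((A\psi)\circ g_q)$. Let
$A_q\psi=q^{-1}\sum_{i=1}^q\psi\circ R_{i/q}$. Since $g_q$ commutes with
$R_{1/q}$,
\begin{equation}\label{e42}
A(\psi\circ g_q)=A((A_q\psi)\circ g_q).
\end{equation}
Now $A_q\psi\to A\psi$ uniformly for $\psi\in F'$, so it suffices to replace
$(g_q)$ by $(g_{Nq})$ with $N$ large. \qed

\section{Invariant measures: the proof of Proposition \ref{p2}}

The hypothesis that $K$ is a simplex is used only in the following lemma.

\begin{lemma}\label{l51}
The identity of a simplex $K$ is a uniform limit of maps
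$Tx=\sum_{i=1}^ke_i(x)x_i$, where $x_i\in K$ and the $e_i$ are strictly
positive continuous affine functions with sum $1$.
\end{lemma}

{\sc Proof}. By a theorem of Lazar and Lindenstrauss \cite{LL}, $K$ is the
inverse limit of a sequence of finite dimensional simplices $\Delta_n$ under
surjective affine maps. The projections $K\to\Delta_n$ are onto, and the
diameters of their fibres tend to $0$ uniformly. Let the $e_i$ be the
barycentric coordinates of the projection, and let the $x_i$ lie over the
vertices. Then $x$ and $Tx$ lie in the same fibre. For strict positivity,
replace $e_i$ by $(1-\delta)e_i+\delta/k$. \qed

\bigskip
The next lemma corrects the error $T\kappa\neq\kappa$.

\begin{lemma}\label{l52}
For any compact $F\subset C(B)$ and $\delta>0$, there is a neighbourhood $\NN$
of $m$ in $\PP(B)$ with the following property. For each $\nu\in\NN$, there are
$c>0$ and a linear mass preserving map $\mu\mapsto\mu'$ of the positive
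measures on $B$ such that
$$
\nu'=m,\qquad \mu'\geq c\,\mu(B)\,m,\qquad
\max_{\varphi\in F}\abs{\mu'(\varphi)-\mu(\varphi)}\leq\delta\mu(B).
$$
\end{lemma}

{\sc Proof}. Partition $B$ into finitely many sets $B_a$ of positive measure
and null boundary, on which the functions of $F$ oscillate by less than
$\delta/4$. Call two of them adjacent if their closures meet. The resulting
graph is connected. If $\nu$ is near $m$, the numbers $\nu(B_a)-m(B_a)$ are
small and have sum $0$. They can therefore be removed by moving small masses
along the edges of a spanning tree. This gives a nonnegative matrix $(t_{ab})$
with row sums $\nu(B_a)>0$ and column sums $m(B_b)$, such that $t_{ab}=0$
unless $B_a$ and $B_b$ are equal or adjacent. For small $c$, put
$$
\mu'=(1-c)\sum_{a,b}\frac{\mu(B_a)\,t_{ab}}{\nu(B_a)\,m(B_b)}\,m|_{B_b}
+c\,\mu(B)\,m.
$$
The three properties follow at once. \qed

\begin{lemma}\label{l53}
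Given positive numbers $w_1,\dots,w_k$ with sum $1$ and $0<\delta<1$, there is
a smooth partition of unity $(\chi_i)$ on $B$ such that $m(\chi_i)=w_i$ and
$m\{\chi_i=1\}\geq(1-\delta)w_i$. In particular the $\chi_i$ are linearly
independent.
\end{lemma}

{\sc Proof}. Let $u$ be a Morse function on $B$. The measure $u_*m$ has no
atoms. For $0<i<k$, take a smooth nondecreasing function $\sigma_i$ which rises
from $0$ to $1$ in a short interval, translated so that
$m(\sigma_i\circ u)=w_{i+1}+\dots+w_k$. If these intervals are short enough,
they are disjoint and have small $u_*m$ measure. Put
$\chi_i=(\sigma_{i-1}-\sigma_i)\circ u$, where $\sigma_0=1$ and $\sigma_k=0$.
\qed

\bigskip
We now prove Proposition \ref{p2}. Put $\Psi=H_*^{-1}\Phi:K\to\PP(B)$ and
$\delta=\epsilon/10$. Let $\NN$ be given by Lemma \ref{l52} for
$F=\{A(\varphi\circ H):\varphi\in\Lambda\}$. Choose $T$ by Lemma \ref{l51} so
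that for all $x\in K$,
$$
\dist(Tx,x)<\epsilon/2,\qquad\nm{\Phi(Tx)-\Phi(x)}<\delta,\qquad
\Psi(T\kappa)\in\NN.
$$
Apply Lemma \ref{l52} with $\nu=\Psi(T\kappa)$, and put $\nu_i=\Psi(x_i)'$ and
$w_i=e_i(\kappa)$. Then
$$
\sum_iw_i\nu_i=m,\qquad H_*\nu_i\geq cm,\qquad
\nm{H_*\nu_i-\Phi(x_i)}\leq\delta.
$$
With $(\chi_i)$ as in Lemma \ref{l53}, the first equality shows that
$$P\varphi=\sum_i\nu_i(\varphi)\chi_i$$
is doubly stochastic. Fix $\eta>0$ smaller than both $\delta$ and
$c\min_zm(\varphi_z)$, with $\varphi_z$ as in (\ref{ball}).

We claim that $H'=Hg$ has a marking satisfying (i)--(iv) for {\em every}
$g\in G$ such that
\begin{equation}\label{e51}
\max_{\varphi\in\Lambda}\nm{A(\varphi\circ H\circ g)-PA(\varphi\circ H)}<\eta.
\end{equation}
By Proposition \ref{p4}, this will finish the proof.

Integrating (\ref{e51}), we get
\begin{equation}\label{e52}
\Bigl\Vert H'_*\mu-\sum_i\mu(\chi_i)H_*\nu_i\Bigr\Vert<\eta,\qquad
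\forall\mu\in\PP(B).
\end{equation}
So $H'_*\mu$ is within $2\delta$ of $\Phi(\sum_i\mu(\chi_i)x_i)$, which proves
(ii). Also $H'_*\mu(\varphi_z)>c\,m(\varphi_z)-\eta>0$, which proves (iv).
Define
$$
\Phi'(x)=\sum_ie_i(x)\,H'_*(\chi_im/w_i).
$$
Then $\Phi'(\kappa)=H'_*m=m$, so $\Phi'$ is a marking of $H'$. The measure
$\mu=\chi_im/w_i$ satisfies $\mu(\chi_i)\geq1-\delta$, and (\ref{e52}) gives
$\nm{H'_*\mu-\Phi(x_i)}<4\delta$. Hence $\nm{\Phi'(x)-\Phi(Tx)}<4\delta$, and
(i) follows. Finally, if $\Phi'(x)=\Phi'(x')$, then $e_i(x)=e_i(x')$ for all
$i$, by the linear independence of the $\chi_i$. Thus $Tx=Tx'$, and (iii)
follows.

This completes the proof of Proposition \ref{p2} and of Theorem \ref{T1}.

\section{The real analytic case}

On $\T^d$, let $R$ translate the first coordinate, and put $M^\C=(\C/\Z)^d$. On
$S^{2k-1}\subset\C^k=\R^{2k}$, let $R_tz=e^{2\pi it}z$, and let $M^\C$ be the
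quadric $\sum_jz_j^2=1$ in $\C^{2k}$. Let $G^\omega$ be the group of elements
of $G$ which extend to biholomorphisms of $M^\C$. It contains every $R_t$.

The use of such conjugacies is due to \cite{FK2} on spheres; see \cite{BK} for
tori. Density of compositions of shears is a known principle (compare
\cite{BT}). We need the following equivariant form of it.

\begin{lemma}\label{l61}
If $q$ is even, every element of $G_q$ is a uniform limit on $M$ of elements of
$G^\omega$ which commute with $R_{1/q}$.
\end{lemma}

{\sc Proof}. Let $\mathcal V$ be the linear span of those $R_{1/q}$-invariant
vector fields whose flows lie in $G^\omega$. By the Lie--Trotter product
formula and Gronwall's inequality, it suffices to show that every smooth
$R_{1/q}$-invariant divergence free field $Y$ is a uniform limit of elements of
$\mathcal V$.

On $\T^d$, the terms of the Fourier series of $Y$ have the form
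$v\cos(2\pi n\cdot x)$ or $v\sin(2\pi n\cdot x)$, with $v\cdot n=0$ and
$q\mid n_1$. Their flows, such as $x\mapsto x+tv\cos(2\pi n\cdot x)$, lie in
$G^\omega$.

On $S^{2k-1}$, let $X\in\mathfrak u(k)$, and let $p$ be a real polynomial on
$\R^{2k}$ invariant under $R_{1/q}$ and under the flow of $X$. The flow
$z\mapsto\exp(tp(z)X)z$ lies in $G^\omega$, so $pX\in\mathcal V$. Let $\omega$
be a continuous linear functional on the continuous vector fields which
annihilates $\mathcal V$. By the Hahn--Banach theorem, we have to show that
$\omega(Y)=0$. After averaging, we may assume that $\omega$ is
$R_{1/q}$-invariant. The group $U(k)$ acts transitively and preserves
$\mathcal V$. After convolution with a smooth approximate identity on $U(k)$,
we may therefore assume that $\omega$ is a smooth $1$-form, paired with vector
fields by integration against $m$.

Suppose that the flow of $X$ is periodic. The function $\langle\omega,X\rangle$
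is $R_{1/q}$-invariant, so it is orthogonal to all $X$-invariant polynomials.
These are dense in the $X$-invariant continuous functions. Hence the integral
of $\omega$ over each orbit of $X$ vanishes. Every great circle is such an
orbit, because it lies in a complex $2$-plane, and the great circles of $S^3$
are the orbits of the one parameter subgroups of $SU(2)$.

Since $q$ is even, $\omega$ is invariant under the antipodal map. On any great
$2$-sphere, $d\omega$ is therefore the area form times an odd function. By
Stokes' theorem, this function has integral $0$ on every hemisphere. Now
integration over hemispheres is injective on odd functions (Funk's theorem).
Indeed it multiplies the spherical harmonics of odd degree $l$ by
$2\pi P_{l-1}(0)/(l+1)\neq0$, where $P_{l-1}$ is the Legendre polynomial. Thus
$d\omega=0$. So $\omega$ is exact, and it annihilates the divergence free field
$Y$. \qed

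\bigskip
To prove Theorem \ref{T2}, we repeat the induction of Section 2 with
$H_n\in G^\omega$ and $f_n=H_nR_{\beta_n}H_n^{-1}$, where the $\beta_n$ are
irrational. Fix a complete metric on $M^\C$ and an exhaustion of $M^\C$ by
compact sets $X_n$.

At the $n$-th step, first choose $p/q$ close to $\beta_{n-1}$, with $q$ even.
By Proposition \ref{p4}, some element of $G_q$ satisfies (\ref{e51}) for
$H=H_{n-1}$. This condition is $C^0$ open. So by Lemma \ref{l61}, it is also
satisfied by some $g\in G^\omega$ commuting with $R_{1/q}$. Put
$H_n=H_{n-1}g$. By Section 5, $H_n$ has a marking $\Phi_n$ satisfying
(i)--(iv). Finally choose $\beta_n$ close to $p/q$.

Since $H_nR_{p/q}H_n^{-1}=H_{n-1}R_{p/q}H_{n-1}^{-1}$, these choices can be made
so that $D(f_n,f_{n-1})<\epsilon_n$ and $f_n$ is within $2^{-n}$ of $f_{n-1}$
on $X_n$. As in Section 2, the limit $f$ is a diffeomorphism of type
$(K,\kappa)$. It extends holomorphically to $M^\C$, and so it is real analytic.

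\section{Automorphic measures}

In this section we prove Theorem \ref{T3}. As in \cite{Ma}, we insert a map
whose Jacobian takes finitely many prescribed values off a small set.

For a diffeomorphism $g$, put $L_g^s\psi=(Jg)^s\,\psi\circ g$ and
$(g^s_*\mu)(\psi)=\mu(L^s_g\psi)$. Then $(gh)^s_*=g^s_*h^s_*$ and $g^1_*m=m$.
For a nonzero positive measure $\mu$, write $[\mu]=\mu/\nm\mu$. Note that
\begin{equation}\label{e70}
\nm{[\mu]-[\tilde\mu]}\leq2\nm{\mu-\tilde\mu}/\nm\mu.
\end{equation}
The $s$-automorphic measures of $HR_\alpha H^{-1}$ are exactly the measures
$[H^s_*\nu]$ with $\nu\in\PP(B)$.

Let $s(x)$ be the first coordinate of $x\in\Sigma$, and let $\Sigma_I$ be the
part of $\Sigma$ over an interval $I$. A {\em marking} of a diffeomorphism $H$
is now a continuous map $\Phi:\Sigma\to\PP(M)$, affine on slices, such that
$\Phi(\kappa)=m$ and each $\Phi(x)$ is $s(x)$-automorphic for
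$HR_\alpha H^{-1}$.

\begin{proposition}\label{p7}
Let $\Phi$ be a marking of $H$, let $0<\epsilon<1$, and let $I=[-n,n]$ with
$n\in\N$. There is an admissible family $(g_q)$ such that for every $q$, the
diffeomorphism $H'=Hg_q$ has a marking $\Phi'$ with the following properties.

\noindent{\rm (i)} $\nm{\Phi'(x)-\Phi(x)}<\epsilon$ for all $x\in\Sigma_I$.

\noindent{\rm (ii)} If $(s,\mu)\in\AAA(H'R_\alpha H'^{-1})$ and $s\in I$, then
$\abs{s-s(x)}+\nm{\mu-\Phi(x)}<\epsilon$ for some $x\in\Sigma_I$.

\noindent{\rm (iii)} If $s\in I$, $x,x'\in\Sigma_s$ and $\Phi'(x)=\Phi'(x')$,
then $\dist(x,x')<\epsilon$.

\noindent{\rm (iv)} $H'_*\PP(B)\subset\OO_\epsilon$.
\end{proposition}

Theorem \ref{T3} follows by the induction of Section 2, with $I=[-n,n]$ at the
$n$-th step. Indeed $I\times\PP(M)$ is compact, and the equation defining
$\AAA(f)$ passes to $C^1$ limits. So (ii) and (iv) persist when $f_n$ is
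slightly perturbed, which replaces (\ref{e21}). By (iii), we can impose
(\ref{e22}) for points of a common slice over $I$. The markings converge
uniformly on each $\Sigma_I$ to a map $\Phi$, and $x\mapsto(s(x),\Phi(x))$ is a
proper continuous injection of $\Sigma$ into $\AAA(f)$. Its image is closed,
and is dense by (ii). So it is a homeomorphism onto $\AAA(f)$. By (iv), $f$ is
minimal.

We turn to the proof of Proposition \ref{p7}. By Moser's theorem \cite{Mo}, any
positive smooth function on $B$ with integral $1$ is the Jacobian of a
diffeomorphism isotopic to the identity. Using a connection, we lift it to a
diffeomorphism $\gamma$ of $M$ which commutes with $R$ and has the same
Jacobian. Taking $J\gamma=A(JH)$ and replacing $H$ by $H\gamma^{-1}$, we may
assume that $A(JH)=1$. Then $H^1_*$ preserves the mass of measures on $B$.

\begin{lemma}\label{l71}
There are continuous functions $e_1,\dots,e_k$ on $\Sigma$, affine on slices,
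with $\inf e_i>0$ and $\sum_ie_i=1$, numbers $\lambda_1,\dots,\lambda_l>0$, and
finite measures $\nu_{ij}$ on $B$, each bounded below by a positive multiple of
$m$, such that
$$
\nu_i(s)=\sum_j\lambda_j^s\nu_{ij}\quad\mbox{and}\quad
\mu_i(s)=[H^s_*\nu_i(s)]
$$
have the following properties.

\noindent{\rm (a)} $\nm{\sum_ie_i(x)\mu_i(s(x))-\Phi(x)}<\epsilon/3$ for all
$x\in\Sigma_I$.

\noindent{\rm (b)} For each $s\in I$, there is $t\in I$ with
$\abs{s-t}<\epsilon/3$ such that all the $\mu_i(s)$ are within $\epsilon/3$ of
$\Phi(\Sigma_t)$.

\noindent{\rm (c)} If $s\in I$, $x,x'\in\Sigma_s$ and $e_i(x)=e_i(x')$ for all
$i$, then $\dist(x,x')<\epsilon$.

\noindent{\rm (d)} $\sum_ie_i(\kappa)[\nu_i(1)]=m$.
\end{lemma}

{\sc Proof}. We first obtain (c), together with (a) and (b) with errors
$O(\delta)$, for any small $\delta>0$. The implied constants are absolute.

\smallskip\noindent{\sc Step 1}: {\em Near one slice.}
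For $t\in I$, apply Lemma \ref{l51} to $\Sigma_t$, obtaining points $x^t_a$ and
functions $e^t_a$. Restrictions of continuous affine functions of $[0,1]^\N$
are uniformly dense among those of $\Sigma_t$. So we may assume that the
$e^t_a$ are affine on $[0,1]^\N$, with sum $1$, and regard them as functions on
$\Sigma$. Define measures $\nu^t_a$ on $B$ by $H^t_*\nu^t_a=\Phi(x^t_a)$.

If the approximation is close enough, then by compactness there is
$r(t)\in(0,\delta)$ such that, whenever $\abs{s(x)-t}<2r(t)$,
\begin{equation}\label{e71}
e^t_a(x)>0,\qquad
\Bigl\Vert\sum_ae^t_a(x)\Phi(x^t_a)-\Phi(x)\Bigr\Vert<\delta,
\end{equation}
and $\sum_ae^t_a(x)x^t_a$ is at distance less than $\epsilon/2$ from $x$ in
$[0,1]^\N$. We also require $\nm{H^s_*\nu^t_a-\Phi(x^t_a)}<\delta$ for $s$ in
$V_t=(t-r(t),t+r(t))$.

\smallskip\noindent{\sc Step 2}: {\em Patching.}
Cover $I$ by finitely many $V_t$. Take continuous functions $\beta_t\geq0$ with
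compact support in $V_t$, whose sum is $1$ on $I$ and at most $1$ on $\R$. Let
$i$ run through the pairs $(t,a)$, let $k$ be their number, and put
$$
e_i(x)=(1-\delta)\beta_t(s(x))e^t_a(x)
+\frac1k\Bigl(1-(1-\delta)\sum_u\beta_u(s(x))\Bigr).
$$
Property (c) follows by considering any $t$ with $\beta_t(s)>0$.

Choose cutoff functions $\tilde\beta_t$, supported in $V_t$ and equal to $1$ on
the support of $\beta_t$. For $s\in I$ put
$$
\tilde\nu_i(s)=\tilde\beta_t(s)\nu^t_a
+(1-\tilde\beta_t(s))\sum_u\beta_u(s)\nu^u_1.
$$
By (\ref{e71}), $\sum_ie_i(x)H^s_*\tilde\nu_i(s)$ is within $O(\delta)$ of
$\Phi(x)$ for $x\in\Sigma_s$.

Given $s\in I$, let $V_t$ be a longest interval of the cover which contains
$s$. If $s\in V_u$, then $\abs{u-t}<2r(t)$, so by (\ref{e71}) each
$\Phi(x^u_b)$ is within $\delta$ of the convex set $\Phi(\Sigma_t)$. Each
$\tilde\nu_i(s)$ is a convex combination of measures $\nu^u_b$ with $s\in V_u$.
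Hence all the $H^s_*\tilde\nu_i(s)$ are within $2\delta$ of $\Phi(\Sigma_t)$.
In particular their masses are $1+O(\delta)$.

\smallskip\noindent{\sc Step 3}: {\em Exponential sums.}
(Ratios of exponential sums serve a similar purpose in \cite{CV}.) Take finely
spaced points $s_1,\dots,s_l$ of $I$, and then a large $C$. The average of the
$\tilde\nu_i(s_j)$ with weights proportional to $e^{-C(s-s_j)^2}$ approximates
$\tilde\nu_i(s)$ uniformly on $I$. This average is proportional to
$\sum_j\lambda_j^s\nu_{ij}$, where
$$
\lambda_j=e^{2Cs_j},\qquad\nu_{ij}=e^{-Cs_j^2}\,\tilde\nu_i(s_j).
$$
So (a) and (b) hold with errors $O(\delta)$.

\smallskip\noindent{\sc Step 4}: {\em Correction at $s=1$.}
Let $F=\{AL^s_H\varphi:\varphi\in\Lambda,\ s\in I\}$. The functions $(JH)^s$,
$s\in I$, have a positive lower bound. By (\ref{e70}), we can therefore choose
$\NN$ in Lemma \ref{l52}, independently of $\delta$, so that the corrections
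satisfy $\nm{[H^s_*\mu']-[H^s_*\mu]}<\epsilon/6$ for all $\mu\neq0$ and
$s\in I$.

Put $\nu=\sum_ie_i(\kappa)[\nu_i(1)]$. Then
$H^1_*\nu=\sum_ie_i(\kappa)\mu_i(1)$ is within $O(\delta)$ of $m=H^1_*m$. So
$\nu\in\NN$ if $\delta$ is small. Replacing each $\nu_{ij}$ by $\nu_{ij}'$
gives (d) and the lower bounds, while (a) and (b) hold as stated. \qed

\bigskip
Put $v_i=e_i(\kappa)$.

\begin{lemma}\label{l72}
For any $\eta>0$, there are a linearly independent smooth partition of unity
$(\chi_i)$ on $B$ and an admissible family $(g_q)$ such that for every $q$ and
$s\in I$, the following hold for $H'=Hg_q$.

\noindent{\rm (1)} Every $[H'^{\,s}_*\nu]$, $\nu\in\PP(B)$, is within $\eta$ of
the convex hull of the $\mu_i(s)$.

\noindent{\rm (2)} $\mu'_i(s)=[H'^{\,s}_*(\chi_im)]$ is within $\eta$ of
$\mu_i(s)$.

\noindent{\rm (3)} $v'_i=\nm{H'^{\,1}_*(\chi_im)}$ is within $\eta$ of $v_i$.
\end{lemma}

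{\sc Proof}. The measures $[\nu_i(s)]$ do not change if we multiply $\nu_{ij}$
by a constant depending on $i$, or all the $\lambda_j$ by one constant. So we
may assume that $\sum_j\nm{\nu_{ij}}=1$ for each $i$, and that the numbers
$w_i=v_i/\nm{\nu_i(1)}$ have sum $1$. Then (d) reads
\begin{equation}\label{e72}
\sum_{i,j}w_i\lambda_j\nu_{ij}=m.
\end{equation}
The numbers $t_{ij}=w_i\nm{\nu_{ij}}$ satisfy
$\sum t_{ij}=\sum\lambda_jt_{ij}=1$. Let $(\zeta_{ij})$ be a partition of unity
given by Lemma \ref{l53} for the weights $t_{ij}$ and a small $\delta$. Put
$\chi_i=\sum_j\zeta_{ij}$, so that $m(\chi_i)=w_i$. Take $\gamma$ commuting
with $R$ such that
$$J\gamma=\sum_{i,j}\lambda_j\zeta_{ij},$$
and define
$$
U\varphi=\sum_i\frac{m(\chi_i\varphi)}{w_i}\,\chi_i,\qquad
V\varphi=\sum_{i,j}[\nu_{ij}](\varphi)\,
\frac{\lambda_j\zeta_{ij}}{J\gamma}\circ\gamma^{-1}.
$$
Clearly $U\in\DD$. The function $(\lambda_j\zeta_{ij}/J\gamma)\circ\gamma^{-1}$
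has integral $\lambda_jt_{ij}$, so $V\in\DD$ by (\ref{e72}).

Off a set of measure at most $\delta$, one of the $\zeta_{ij}$ equals $1$, and
there $J\gamma=\lambda_j$. Everywhere $J\gamma$ lies between $\min\lambda_j$
and $\max\lambda_j$. Hence for $s\in I$,
$$
\nm{UL^s_\gamma V\varphi-P_s\varphi}\leq C\delta\nm\varphi,
\qquad\mbox{where}\quad P_s\varphi=\sum_i\nu_i(s)(\varphi)\,\chi_i,
$$
and $C$ does not depend on $\delta$.

Let $F$ be as in Step 4. By Proposition \ref{p4}, take a family $(g^V_q)$
realizing $V$ on $F$, and a family $(g^U_q)$ and an integer $L$ realizing $U$
on the compact set $\bigcup_{s\in I}L^s_\gamma VF$. The family
$$g_q=g^V_{Lq}\,\gamma\,g^U_q$$
is admissible. For $\varphi\in F$ we have $L^s_{g_q}\varphi=\xi\circ g^U_q$,
where $\xi=L^s_\gamma(\varphi\circ g^V_{Lq})$. The function $\xi$ is invariant
under $R_{1/(Lq)}$ and bounded independently of $q$, and
$A\xi=L^s_\gamma A(\varphi\circ g^V_{Lq})$ is close to $L^s_\gamma V\varphi$.
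By (\ref{real}), $AL^s_{g_q}\varphi$ is as close as we please to
$UL^s_\gamma V\varphi$.

The Jacobian of $g_q$ is invariant under $R_{1/q}$ and has the same bounds as
$J\gamma$. So, exactly as in (\ref{e42}), after replacing $q$ by $Nq$ we may
assume that $AL^s_{g_q}\psi$ is close to $AL^s_{g_q}A\psi$ for
$\psi\in L^s_H\Lambda$, $s\in I$. Altogether we can arrange that
$$
\Bigl\Vert H'^{\,s}_*\nu-\sum_i\nu(\chi_i)H^s_*\nu_i(s)\Bigr\Vert
<(C+1)\delta,\qquad\forall\nu\in\PP(B),\ \ s\in I.
$$
The masses of the $H^s_*\nu_i(s)$ have positive upper and lower bounds which do
not depend on $\delta$. So (1) follows from (\ref{e70}) when $\delta$ is small.
Taking $\nu=\chi_im/w_i$, for which $\nu(\chi_i)\geq1-\delta$, gives (2). It
also gives (3), since $w_i\nm{H^1_*\nu_i(1)}=v_i$. \qed

\bigskip
To finish the proof of Proposition \ref{p7}, take $\eta$ smaller than every
$\inf e_i$ and than $\epsilon/(3k+3)$. The measures $\mu'_i(s)$ are defined and
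linearly independent for all $s\in\R$. Put
$$
\Phi'(x)=\sum_i\bigl(e_i(x)+v'_i-v_i\bigr)\,\mu'_i(s(x)).
$$
Since $\sum_iv'_i\mu'_i(1)=H'^{\,1}_*m=m$, we have $\sum_iv_i'=1$ and
$\Phi'(\kappa)=m$. So the coefficients are positive with sum $1$, and $\Phi'$
is a marking of $H'$.

Property (i) follows from (a), (2) and (3). Property (ii) follows from (b), (1)
and the convexity of $\Phi(\Sigma_t)$. Property (iii) follows from (c) and
linear independence. Finally, each $\mu_i(0)$ is bounded below by a positive
multiple of $H_*m$, so (1) gives (iv) if $\eta$ is small enough. This proves
Proposition \ref{p7} and Theorem \ref{T3}.

\end{document}
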